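# Instance-Optimal Spanners Beyond Euclidean Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le, Solomon, Than, Tóth and Zhang [FOCS 2024] approximated the sparsest and the lightest $(1+\epsilon)$-spanner of a Euclidean point set within a constant factor, using stretch $1+\epsilon\cdot 2^{O(\log^*(d/\epsilon))}$. They later proved an analogue for planar graphs. Both proofs depend on the geometry of the input. We determine the price of instance optimality when this geometry is absent.

- In **every doubling metric**, we construct a spanner of stretch $1+\epsilon\log^{1+o(1)}(1/\epsilon)$ whose size and weight are both within a factor $1+\eta$ of the per-instance optima, for any fixed $\eta>0$ and all sufficiently small $\epsilon$. The weight guarantee also holds in **every minor-free graph**. In **arbitrary weighted graphs**, both guarantees hold with stretch $(1+\epsilon)^{O(\log n\log^* n)}$. The running times are polynomial, with no exponential dependence on $1/\epsilon$ or $1/\eta$.
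- The logarithm is **necessary**. Unless NP has randomized quasi-polynomial-time algorithms, one cannot efficiently achieve stretch $1+\epsilon\log^{1-\gamma}(1/\epsilon)$ with weight within a constant factor of the optimum, for any $\gamma>0$. This holds even for metrics that embed in the line with distortion $1+o(1)$.

For weight, the stretch blow-up needed for instance optimality is therefore $\log^{1\pm o(1)}(1/\epsilon)$ in doubling metrics and $\log^{1\pm o(1)}n$ in general graphs.

## 1 Introduction

A *$t$-spanner* of a connected graph $G$ with positive edge weights is a subgraph $H$ with $\mathsf{dist}_H\le t\cdot\mathsf{dist}_G$. We view a finite metric as a complete graph and identify a spanner with its edge set $E$. Its size is $|E|$ and its total weight is $\|E\|$. We write $E_{\rm spa}$ and $E_{\rm light}$ for a sparsest and a lightest $(1+\epsilon)$-spanner of the input.

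**Existential optimality.** In a metric of doubling dimension $d$, the greedy $(1+\epsilon)$-spanner [ADD+93] exceeds a minimum spanning tree in size and weight by a factor of at most $\epsilon^{-O(d)}$ [Smi09, Got15, FS20, BLW19]. In minor-free graphs the factor for weight is $\mathrm{poly}(1/\epsilon)$ [BLW17]. A polynomial dependence on $1/\epsilon$ is unavoidable on the worst inputs, but a particular input may have a much cheaper spanner.

**Bicriteria instance optimality.** Following Le et al. [LST+24], call an algorithm *$(c,\kappa)$-instance optimal* for a cost measure if it always returns a $(1+c\epsilon)$-spanner costing at most $\kappa$ times the cheapest $(1+\epsilon)$-spanner. They showed that the greedy algorithm fails this test badly, and achieved $c=2^{O(\log^*(d/\epsilon))}$ and $\kappa=O(1)$ in $\mathbb R^d$. In [LST+25] they obtained the corresponding result for weight in planar graphs.

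The Euclidean proof uses the fact that nearly shortest paths with a common edge are mostly nearly parallel. The planar proof uses a laminar family of regions. Neither tool is available in doubling metrics or minor-free graphs. Moreover, both proofs lose a large constant factor in cost.

> **Question 1.1.** What stretch blow-up $c$ is needed for instance optimality in doubling metrics, minor-free graphs and general graphs? Can the ratio $\kappa$ be brought arbitrarily close to $1$?

### 1.1 Our Contribution

**Hard instances.** The log-star bound does not survive even a slight perturbation of the line.

**Theorem 1.1 (Lower bound).** *Fix $\gamma>0$ and let $c=\log^{1-\gamma}(1/\epsilon)$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$, no $\mathrm{poly}(n,1/\epsilon)$-time algorithm is $(c,c)$-instance optimal for weight. This holds even when $\log(1/\epsilon)=\Theta(\log n)$ and the input is an $n$-point metric that embeds in the line with distortion $1+o(1)$. For each constant $c$, the same conclusion holds unless $\mathrm{NP}\subseteq\mathrm{BPP}$.*

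These metrics have doubling dimension $O(1)$.

**Main results.** We match the lower bound, with a ratio arbitrarily close to $1$. Throughout, $\eta\in(0,1)$, and running times are polynomial in the input length and $1/\eta$.

**Theorem 1.2 (Doubling metrics).** *For every $d$ there is a constant $K_d$ with the following property. Let $\epsilon<1/16$ and*
$$c=K_d\,\eta^{-2}\log(1/\epsilon)\,(\log\log(1/\epsilon))^7,$$
*and suppose that $c\epsilon\le1$. Given a metric of doubling dimension $d$, a deterministic polynomial-time algorithm finds a $(1+c\epsilon)$-spanner $E$ with*
$$|E|\le(1+\eta)|E_{\rm spa}|\qquad\text{and}\qquad\|E\|\le(1+\eta)\|E_{\rm light}\|.$$

**Theorem 1.3 (Minor-free graphs).** *Let $\epsilon$ and $c$ be as in Theorem 1.2, with $K_d$ replaced by a constant depending only on $h$. Given a weighted $K_h$-minor-free graph, one can find in expected polynomial time a $(1+c\epsilon)$-spanner of weight at most $(1+\eta)\|E_{\rm light}\|$.*

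**Theorem 1.4 (All graphs).** *Given any weighted $n$-vertex graph and any $\epsilon>0$, a deterministic polynomial-time algorithm finds a spanner $E$ of stretch $(1+\epsilon)^{O(\log n\,(\log^*n+1/\eta))}$ with $|E|\le(1+\eta)|E_{\rm spa}|$ and $\|E\|\le(1+\eta)\|E_{\rm light}\|$.*

**Remark.** For Euclidean and planar inputs, our bounds are incomparable with [LST+24, LST+25]: the cost is smaller and the stretch is larger. Our lower bound concerns weight in doubling metrics and general graphs. It leaves open whether the logarithm is needed for size, or in minor-free graphs.

### 1.2 Related Work

Hardness of approximation for spanners in general graphs was developed in [Kor01, EP07, DKR16]. Instance-optimal spanners of unweighted unit disk graphs are studied in [UDG26].

Several of our tools adapt earlier ideas. Substitute edges, helper edges and the stitching of earlier purchases along an optimal path come from [LST+24]. Repeating a set cover step $\log^*$ times goes back to the asymmetric $k$-center algorithm of [PV98], and the matching hardness proof [CGH+05] stacks hard covering instances, as we do. Sparse partitions are from [JLN+05]. Our reduction uses a multi-prover test in the style of Feige [Fei98], and forces unique paths by vectors in convex position, as in [Hes03, CE06].

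## 2 Technical Overview

**Rigid edges.** Call an edge *rigid* if every nearly shortest detour for it has one dominant edge. An optimal spanner must contain such a dominant edge, so serving the rigid edges is a covering problem. We solve it within a factor $1+\eta$ by rounding the same linear program repeatedly. Every other edge can be replaced by shorter edges, at a small loss of stretch per scale. Only $O(\log n)$ scales matter for any pair, and this proves Theorem 1.4.

**Helper edges.** To remove the dependence on $n$, we must stop the loss from accumulating. We do so once every $\tilde O(\log(1/\epsilon))$ scales, by buying helpers for paths that consist mostly of tiny edges. Two nearly shortest paths can share a helper if they visit the same two small, distant clusters. A cluster of mass $m$, measured in units of its diameter, then needs about $m^2$ helpers, but it can pay for only about $m$.

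We therefore serve only its subclusters of mass at least about $\sqrt m$, which it can afford. If a point is missed at many consecutive levels, the mass around it squares at each level. After $O(\log\log(1/\epsilon))$ levels, this mass pays for an entire worst-case spanner.

**Lightness.** Heavy clusters are paid for by the minimum spanning tree. Light clusters buy helpers only when a nearby pair has large stretch, and we charge them to the optimal path of that pair. Each optimal edge is charged at most twice. Helpers can be made very short, so their total cost is an $\eta$-fraction of the optimum.

**Lower bound.** A single Label Cover instance cannot defeat a large stretch blow-up. The edges that represent labels must themselves be spanned, so an algorithm can route through their detours. We stack $M$ levels, in which the label edges of one level are the demands of the next.

Two difficulties arise. First, a path could change its label by passing through a shared edge at a lower level. Nested families of directions on a parabola prevent this. Second, an algorithm could save a constant factor at each level. We encode labels by pairwise independent hash functions, and show that in a NO instance the paths of a well-spread set of demands remain almost disjoint through all levels.

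## 3 Preliminaries

We write $\|e\|$ for the weight of an edge, $\|P\|$ for the length of a walk, and $\|xy\|$ for a distance in a metric. The weight of a minimum spanning tree of a point set $Y$ is $\mathsf{mst}(Y)$. Logarithms are binary.

For the weight objective, a graph is equivalent to its shortest-path metric, since an edge of the metric can be replaced by a shortest path.

**Definition 3.1.** For a given $\epsilon$, a metric $X$ is *$(\alpha,\beta,s)$-tame*, where $\alpha,\beta,s\ge1$, if the following can be computed in polynomial time.

- **(T1)** For each $\delta>0$, a partition of $X$ into parts of diameter at most $\beta\delta$, such that every set of diameter at most $\delta$ meets at most $s$ parts.
- **(T2)** For each $Y\subseteq X$, a graph on $X$ of weight at most $\alpha\cdot\mathsf{mst}(Y)$ in which every pair from $Y$ has stretch at most $1+\epsilon$.

**Lemma 3.1.** *A metric of doubling dimension $d$ is $(\epsilon^{-O(d)},2,2^{O(d)})$-tame, and the graphs in (T2) can be taken to have at most $\alpha|Y|$ edges. The metric of a $K_h$-minor-free graph is $(O_h(\mathrm{poly}(1/\epsilon)),O(h),O(h^2))$-tame, allowing expected polynomial time.*

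*Proof.* In a doubling metric, use the Voronoi cells of a $\delta$-net and the greedy spanner of $Y$ [Smi09, BLW19].

For minor-free graphs, (T2) is the subset spanner theorem [CFKL20, Theorem 1]. By [Fil24, Theorem 1], there is a family of clusters of diameter $O(h\delta)$ such that each ball of radius $\delta$ lies in some cluster and each point lies in $O(h^2)$ clusters. Assign each point to a cluster containing its $\delta$-ball. If a set of diameter at most $\delta$ meets a part, then it lies inside that part's cluster. This gives (T1). ∎

**Lemma 3.2 (Windows).** *Let $F$ be a set of edges of a directed path $P$. Suppose that each $f\in F$ has a number $\omega(f)$ with $\|f\|\le\omega(f)\le\|P\|/200$. Then $P$ has edge-disjoint subpaths, called windows, of total length at least $\|F\|-\|P\|/50$. Each window starts with some $f\in F$ and has length in $[\omega(f),101\omega(f)]$.*

*Proof.* Let $W(f)$ be the shortest subpath that starts with $f$ and has length at least $\omega(f)$. Discard $f$ if $W(f)$ does not exist, or if its last edge $g$ is longer than $100\omega(f)$. In the first case, $f$ lies in the last $\|P\|/200$ of the path. In the second, $f$ lies in the portion of length $\|g\|/100$ just before $g$. The discarded edges thus have total length at most $\|P\|/50$. Now repeatedly take $W(f)$ for the first remaining edge $f\in F$ that is not yet covered. ∎

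## 4 Rigid Edges and General Graphs

Let $G$ be any weighted graph, and fix an integer $k$ with $(1+\epsilon)^k\le1.01$.

A *detour* for an edge $e$ is a walk between its endpoints of length at most $(1+\epsilon)^k\|e\|$. The edge $e$ is *rigid* if every detour contains an edge longer than $\frac23\|e\|$. One shortest-path computation tests this.

An edge $g=xy$ is a *substitute* for $f=uv$ if $\|g\|\ge\frac35\|f\|$ and, for one of the two orientations of $g$,
$$\mathsf{dist}_G(u,x)+\|g\|+\mathsf{dist}_G(y,v)\le(1+\epsilon)\|f\|.$$
Every edge is a substitute for itself. A *chain of length $i$* is a sequence $f_0,\dots,f_i$ in which $f_0$ is rigid and each edge is a substitute for the previous one.

**Lemma 4.1.** *Let $e=f_0,\dots,f_i$ be a chain with $i\le k$. Then $\|f_i\|>\frac23\|e\|$, and $e$ has a detour through $f_i$ of length at most $(1+\epsilon)^i\|e\|$. If $i<k$, then every $(1+\epsilon)$-spanner contains a substitute for $f_i$.*

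*Proof.* The first assertion is trivial for $i=0$. Suppose that it holds for some $i<k$. Then $\|f_i\|\le1.01\|e\|$, and the rest of the detour has length less than $0.35\|e\|$.

Let $Q$ be any walk between the ends of $f_i$ with $\|Q\|\le(1+\epsilon)\|f_i\|$. Replacing $f_i$ by $Q$ gives a detour for $e$ of length at most $(1+\epsilon)^{i+1}\|e\|$. By rigidity, $Q$ has an edge $g$ with $\|g\|>\frac23\|e\|\ge\frac35\|f_i\|$.

Taking $Q$ to be a spanner path proves the last assertion. If $Q$ is the walk through $f_{i+1}$ from the definition of a substitute, then its other edges have total length at most $(\frac25+\epsilon)\|f_i\|<\frac23\|e\|$. Hence $g=f_{i+1}$, which completes the induction. ∎

**Lemma 4.2 (Pruning).** *Let $S$ be a set of rigid edges with $|S|\le a|E_{\rm spa}|$ and $\|S\|\le a\|E_{\rm light}\|$, where $a\ge 2$. Suppose that $k$ is at least a sufficiently large constant times $\log^*a+1/\eta$. In deterministic polynomial time one can find an edge set $R$ with*
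$$|R|\le(1+\eta)|E_{\rm spa}|,\qquad\|R\|\le(1+\eta)\|E_{\rm light}\|,$$
*such that every $e\in S$ has a detour through an edge of $R$ longer than $\frac23\|e\|$. The hypothesis on $|S|$ is needed only for the bound on $|R|$.*

*Proof.* Let $\mathbf C$ denote size or weight, and let $\mathsf{opt}$ be the corresponding optimum. Minimize $\sum_g\mathbf C(g)x_g$ over $x\ge0$, subject to the following constraints: for every edge $f$ that ends a chain of length less than $k$, the values $x_g$ of its substitutes sum to at least $1$. By Lemma 4.1, the minimum is at most $\mathsf{opt}$.

Suppose that the current set $S$ has cost at most $a_i\cdot\mathsf{opt}$. Sample each edge $g$ independently with probability $\min\{1,x_g\ln a_i\}$. Replace each $f\in S$ by a sampled substitute if it has one, and keep $f$ otherwise. An edge is kept in this way with probability at most $1/a_i$. The new set therefore has expected cost at most $a_{i+1}\cdot\mathsf{opt}$, where $a_{i+1}=1+\ln a_i$. The method of conditional expectations makes the round deterministic.

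Starting from $a_0=1.01a$, we reach $a_i\le2$ in $O(\log^*a)$ rounds. After that, $1/(a_i-1)$ grows by at least $1/6$ per round, because $\ln(1+z)\le z-z^2/6$ on $[0,1]$. Thus $O(1/\eta)$ further rounds give $a_i\le1+\eta$.

Run this process first for size and then for weight, using at most $k$ rounds in total. Each original edge follows a chain, so Lemma 4.1 supplies the detours. It also shows that the first run increases the weight by a factor of at most $1.01$. The second run does not increase the size. ∎

**Proof of Theorem 1.4.** Take $k=\Theta(\log^*n+1/\eta)$. If $(1+\epsilon)^k>1.01$, return a minimum spanning tree, whose stretch is less than $n\le(1+\epsilon)^{O(k\log n)}$.

Otherwise apply Lemma 4.2 to all rigid edges and return $R$. A rigid edge $uv$ has weight at most $\frac32\mathsf{dist}_G(u,v)\le\frac32\|E_{\rm light}\|$, so we may take $a=n^2$.

Every edge $e$ has a detour in which all edges outside $R$ have length at most $\frac23\|e\|$. This follows from Lemma 4.2 if $e$ is rigid, and from the definition otherwise. Start with a shortest $x$–$y$ path, of length $\ell$, and replace all edges outside $R$ by such detours. Do this $T=\lceil\log_{3/2}2n\rceil$ times, and then remove cycles. The resulting path has length at most $(1+\epsilon)^{kT}\ell$. Its edges outside $R$ each have length at most $\ell/(2n)$, and so they total at most $\ell/2$.

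Induction on $\ell$ now shows that the stretch is at most the solution $t$ of $t=(1+\epsilon)^{kT}+(t-1)/2$. This solution satisfies $t\le(1+\epsilon)^{2kT}$. ∎

## 5 Instance-Optimal Spanners in Tame Metrics

Put $D=\lceil\epsilon^{-2}\rceil$ and $L=1+\lceil\log\log(2\alpha D^2)\rceil$. By Lemma 3.1, the next theorem, applied with $\eta/2$, implies Theorems 1.2 and 1.3.

**Theorem 5.1.** *Let $X$ be $(\alpha,\beta,s)$-tame and $\epsilon<1/16$. Let $c=K\beta^3s^5\eta^{-2}L^7\log(1/\epsilon)$ for a large absolute constant $K$, and suppose that $c\epsilon\le1$. In polynomial time one can find a $(1+c\epsilon)$-spanner of weight at most $(1+2\eta)\|E_{\rm light}\|$. If the graphs in (T2) have at most $\alpha|Y|$ edges, then its size is at most $(1+2\eta)|E_{\rm spa}|$.*

We use the parameters
$$k=\Theta(\log^*\alpha+1/\eta),\qquad\lambda=\Theta(kL\log D)\,\epsilon,\qquad q=\left\lfloor\frac{D}{108\beta sL}\right\rfloor,$$
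$$\theta=\frac1{\lceil K_0\beta^3s^4L^3/\eta\rceil},\qquad\sigma=\frac{\theta}{4000sL^2},\qquad\Lambda=\frac{120\lambda}{\sigma}.$$
Here $K_0$ is a large absolute constant, and $K$ is chosen last. Then $\Lambda\le c\epsilon\le1$. We freely use the bounds $1/\epsilon\ge c$ and $D\ge c^2$. In particular, they give $(1+\epsilon)^k\le1.01$, $\theta q\ge4$ and $4000\beta/D\le\epsilon$.

### 5.1 The Algorithm

**Canonical paths.** Let $H_0$ be the spanner given by (T2) for $Y=X$. Apply Lemma 4.2 to its rigid edges, where rigidity refers to the complete graph on $X$, and call the result $R$.

For a pair $x,y$, consider the subgraph of $H_0$ formed by the rigid edges and the edges of length at most $\|xy\|/D^{L+2}$. The *canonical path* $\pi_{xy}$ is a shortest $x$–$y$ path in this subgraph. We call its non-rigid edges *short*.

**Claim 5.1.** *The path $\pi_{xy}$ exists, and each of its subpaths has stretch at most $1+\lambda$.*

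*Proof.* Let $\|uv\|\le2\|xy\|$, and start with a shortest $u$–$v$ path in $H_0$. A non-rigid edge $e$ has a detour whose edges have length at most $\frac23\|e\|$. Routing these edges in $H_0$ gives a walk of length at most $(1+\epsilon)^{k+1}\|e\|$ whose edges have length at most $\frac34\|e\|$. After $O(L\log D)$ rounds of such replacements, the walk lies in the subgraph and has length at most $(1+\lambda)\|uv\|$. Apply this first to $x,y$, and then to any two vertices of $\pi_{xy}$. ∎

**A hierarchy of partitions.** Scale the metric so that all distances exceed $1$, and put $\delta_i=D^i$. We construct nested partitions $\mathcal P_i$ that satisfy (T1) for $\delta=\delta_i$, with $4\beta$ in place of $\beta$.

For $i\le0$, use singletons. For $i>0$, take the partition from (T1) for $3\delta_i$, and move each part of $\mathcal P_{i-1}$ entirely into the part that contains one chosen point of it. The new parts have diameter at most $3\beta\delta_i+8\beta\delta_{i-1}\le4\beta\delta_i$. A set of diameter at most $\delta_i$ meets parts of $\mathcal P_{i-1}$ whose chosen points have diameter at most $3\delta_i$, so it meets at most $s$ new parts. From now on we write $\beta$ for $4\beta$, in the parameters as well. This affects only $K$.

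**Helper edges.** A *reset level* is a multiple $j$ of $L+1$. Fix one, and put $b=j-L$. For $U\in\mathcal P_i$ with $b\le i\le j$, let $N(U)$ be the number of parts of $\mathcal P_b$ inside $U$. Define its mass and its normalized mass by
$$\mu(U)=\delta_bN(U),\qquad m(U)=\mu(U)/\delta_i.$$
The *children* of $U$ are the parts of $\mathcal P_{i-1}$ inside it. For $i>b$, their normalized masses sum to $D\,m(U)$.

For $b<i<j$, a child $V$ of $U\in\mathcal P_i$ is *popular* if $m(V)^2\ge m(U)/2$. Thus $U$ has at most $D\sqrt{2m(U)}$ popular children. A part $V\in\mathcal P_{j-1}$ is *dense* if $m(V)\ge\alpha D^2$.

**Claim 5.2.** *Every point lies in a dense part, or in a popular child of a part of $\mathcal P_i$ for some $b<i<j$.*

*Proof.* Let $m_i$ be the normalized mass of the point's part in $\mathcal P_i$, so $m_b=1$. If the second alternative fails, then $2m_i>(2m_{i-1})^2$ for all $b<i<j$. Hence $2m_{j-1}>2^{2^{L-1}}\ge2\alpha D^2$. ∎

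Let $U\in\mathcal P_i$ with $b<i<j$. A directed subpath $Q$ of a canonical path is *rich for $U$* if $\|Q\|\le\delta_i$ and $Q$ has $3q$ vertices in popular children of $U$ that are pairwise more than $2\beta\delta_{i-1}$ apart along $Q$. Fix $3q$ such vertices and call them the *marks* of $Q$.

**Lemma 5.1 (Sharing helpers).** *One can find at most $2m(U)(D/q)^2$ helper edges, with lengths in $[\theta\delta_i/(500sL),\,\theta\delta_i]$, with the following property. Every path that is rich for $U$ can be rerouted through a helper while its length increases by at most $2\lambda\delta_i$.*

*Proof.* By Claim 5.1, the marks of a rich path lie in distinct children. Define its *box* as the set of $q^2$ ordered pairs $(V,V')$ of children in which $V$ contains one of the first $q$ marks and $V'$ contains one of the last $q$. Greedily choose a maximal family of rich paths with disjoint boxes. There are at most $2m(U)D^2$ ordered pairs of popular children, so the family has at most $2m(U)(D/q)^2$ members.

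Each chosen path contributes one helper. Its middle $q$ marks determine $1/\theta$ edge-disjoint subpaths, each spanning $\lfloor\theta(q-1)\rfloor\ge\theta q/2$ gaps between consecutive marks. The shortest of these has length at most $\theta\delta_i$. Join its endpoints by a helper. By Claim 5.1, the helper has length at least $\theta q\beta\delta_{i-1}/2\ge\theta\delta_i/(500sL)$.

The box of any rich path $Q$ shares a pair $(V,V')$ with the box of a chosen path $Q'$. Let $u,u'$ and $v,v'$ be the corresponding marks of $Q$ and $Q'$. Replace $Q[u,u']$ by the step $uv$, then $Q'[v,v']$ shortcut by its helper, and then the step $v'u'$. We have $\|uv\|,\|u'v'\|\le\beta\delta_{i-1}$, and $Q'[v,v']$ has stretch at most $1+\lambda$. The increase in length is therefore at most $\lambda\delta_i+6\beta\delta_{i-1}\le2\lambda\delta_i$. ∎

For $U\in\mathcal P_j$, let $\mathsf{Help}(U)$ consist of:

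1. the helpers of Lemma 5.1 for all parts inside $U$ at levels $b<i<j$; and
2. the graph from (T2) for a set $Y$ containing one representative of each dense child of $U$.

Here $|Y|\le m(U)/(\alpha D)$ and $\mathsf{mst}(Y)\le|Y|\beta\delta_j$. Summing over the levels gives
$$\|\mathsf{Help}(U)\|\le\zeta\,\mu(U),\qquad\text{where }\ \zeta=2L\theta(D/q)^2+\beta/D=O\!\left(\frac{\eta}{K_0\beta s^2}\right).\tag{1}$$

**The greedy phase.** Put $\omega_j=\delta_j/2000$. For a reset level $j$, call $x,y$ a *$j$-pair* if $\omega_j/2\le\|xy\|\le101\omega_j$. The *surplus* of a pair in the current graph $H$ is
$$\mathsf{sur}(x,y)=(1+\Lambda)\|xy\|-\mathsf{dist}_H(x,y).$$

> **Algorithm.** Set $H\leftarrow R$. Process all pairs $x,y$ in non-decreasing order of distance. If $x,y$ is a $j$-pair and $\mathsf{sur}(x,y)<20\lambda\|xy\|$, call it a *trigger*. In that case, *activate* every $U\in\mathcal P_j$ that meets the ball of radius $1000\omega_j$ around $x$, by adding $\mathsf{Help}(U)$ to $H$. Finally, return $H$.

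The ball has diameter at most $\delta_j$, so a trigger activates at most $s$ parts. There are polynomially many relevant levels and subpaths of canonical paths, so the running time is polynomial.

### 5.2 Stretch Analysis

Fix a pair $x,y$ with $\|xy\|=\ell$. In Lemmas 5.2 and 5.3, assume that every pair at distance less than $\ell$ has nonnegative surplus. For a walk $z_0,\dots,z_p$ from $x$ to $y$ of length at most $(1+\lambda')\ell$, the triangle inequality in $H$ gives
$$\mathsf{sur}(x,y)\ge\sum_a\mathsf{sur}(z_{a-1},z_a)-2\lambda'\ell.\tag{2}$$

**Lemma 5.2.** *We have $\mathsf{sur}(x,y)\ge100\lambda\ell$ in each of the following cases.*

- *(a) Rigid edges make up at least half of the length of $\pi_{xy}$.*
- *(b) The pair is a $j$-pair, and every part of $\mathcal P_j$ that meets $\pi_{xy}$ is active.*

*Proof.* It suffices to find an $x$–$y$ walk of length at most $(1+7\lambda)\ell$ in which edges of $H$ have total length at least $\sigma\ell$. Indeed, the other steps then total less than $\ell$, so they have nonnegative surplus. Each edge $e\in H$ has surplus $\Lambda\|e\|$. Thus (2) gives $\mathsf{sur}(x,y)\ge(\sigma\Lambda-14\lambda)\ell\ge100\lambda\ell$.

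In case (a), replace each rigid edge by its detour from Lemma 4.2. The walk has length at most $(1+\lambda)^2\ell$, and its edges from $R$ total at least $\ell/3$.

Now assume (b) but not (a). The short edges total at least $\ell/2$, and each has length at most $\delta_b$. Classify them by applying Claim 5.2 to their first endpoints. There are $L$ classes, so some class $F$ has $\|F\|\ge\ell/(2L)$.

*Dense parts.* Suppose that the edges of $F$ start in dense parts. The path meets at most $s$ parts of $\mathcal P_j$. So for some $U\in\mathcal P_j$, the edges of $F$ that start in $U$ total at least $\ell/(2sL)$. Let $u$ and $u'$ be their first and last starting points. Reroute $\pi_{xy}[u,u']$ through the representatives of the children containing $u$ and $u'$, joined by their $(1+\epsilon)$-path in $\mathsf{Help}(U)$. Since $\beta\delta_{j-1}\le\epsilon\ell$, this adds at most $7\epsilon\ell$ to the length. The portion in $H$ has length at least $\ell/(4sL)-3\epsilon\ell\ge\sigma\ell$.

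*Popular children.* Suppose that the edges of $F$ start in popular children of parts of $\mathcal P_i$. Divide $\pi_{xy}$ by arc length into at most $3\ell/\delta_i$ half-open intervals of length $\delta_i$. Assign each edge of $F$ to the interval in which it starts. Intervals that receive less than $\delta_i/(12L)$ account for at most $\ell/(4L)$ in total, and no interval receives more than $2\delta_i$. Hence at least $\ell/(8L\delta_i)$ intervals each receive at least $\delta_i/(12L)$.

The vertices in such an interval meet at most $s$ parts of $\mathcal P_i$. For one of these parts $U'$, the assigned edges that start in $U'$ total at least
$$\frac{\delta_i}{12sL}\ge9\beta q\,\delta_{i-1}.$$
Select their starting points greedily with gaps greater than $2\beta\delta_{i-1}$. Each selection accounts for edges of total length at most $3\beta\delta_{i-1}$, so at least $3q$ points are selected. The subpath spanned by the interval's vertices is therefore rich for $U'$.

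Apply Lemma 5.1 in all these intervals. The length increases by at most $6\lambda\ell$, and the helpers used total at least
$$\frac{\ell}{8L\delta_i}\cdot\frac{\theta\delta_i}{500sL}=\sigma\ell.\qquad∎$$

**Lemma 5.3 (Stitching).** *Let $P$ be an $x$–$y$ path whose subpaths all have stretch at most $1+\lambda$. Apply Lemma 3.2 to a set $F$ with $\|F\|\ge\|P\|/2$. If the endpoints $u,v$ of every window satisfy $\mathsf{sur}(u,v)\ge\rho\|uv\|$, where $\rho\ge0$, then $\mathsf{sur}(x,y)\ge(0.24\rho-2\lambda)\ell$.*

*Proof.* The windows total at least $0.48\|P\|$, so the distances between their endpoints total at least $0.24\ell$. Every window, and every edge outside the windows, has length at most $0.52\|P\|<\ell$. Apply (2), treating each window as one step. ∎

**Lemma 5.4.** *Once a pair $x,y$ has been processed, its surplus is nonnegative. If it is a $j$-pair, its surplus is at least $20\lambda\|xy\|$.*

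*Proof.* Surpluses never decrease, and we use induction on the order of processing. A $j$-pair that is not a trigger satisfies the bound by definition. A trigger satisfies it after the activation, by Lemma 5.2(b).

For any other pair, either Lemma 5.2(a) applies, or the set $F$ of short edges makes up at least half of $\pi_{xy}$. In the latter case, let $j$ be the largest reset level with $\omega_j\le\ell/200$. Then $\omega_j\ge\ell/D^{L+2}$, so we may put $\omega(f)=\omega_j$ for all $f\in F$. The endpoints of each window form a $j$-pair that has already been processed. Lemma 5.3 with $\rho=20\lambda$ gives a nonnegative surplus. ∎

Thus the output is a $(1+\Lambda)$-spanner.

### 5.3 Sparsity Analysis

Assume that the graphs in (T2) have at most $\alpha|Y|$ edges. A part $U'$ above level $b$ has $m(U')\le N(U')/D$. Hence, for $U\in\mathcal P_j$,
$$|\mathsf{Help}(U)|\le\frac{2L(D/q)^2+1}{D}\,N(U)\le\frac\eta2\,N(U).$$
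In particular, $\mathsf{Help}(U)$ is empty when $N(U)=1$, so $|\mathsf{Help}(U)|\le\eta(N(U)-1)$ in all cases. The partitions are nested, so the number of edges added to $R$ is at most
$$\eta\sum_{j\text{ reset}}\big(|\mathcal P_{j-L}|-|\mathcal P_j|\big)\le\eta(n-1)\le\eta|E_{\rm spa}|.$$

### 5.4 Lightness Analysis

Call a part $U$ at a reset level $j$ *heavy* if $\mu(U)>16s\beta\delta_j$, and *light* otherwise.

**Lemma 5.5.** *The heavy parts at all reset levels have total mass at most $8s\cdot\mathsf{mst}(X)$.*

*Proof.* Embed $X$ isometrically in $\ell_\infty^n$, and draw a minimum spanning tree with straight segments. We maintain a finite cover of the drawing. Its *cost* is the sum of the diameters of its sets. Initially it consists of very short segments and has cost $\mathsf{mst}(X)$.

Process the reset levels in increasing order. When level $j$ is reached, every set in the cover will have diameter at most $\delta_b/2$, where $b=j-L$. Let $M_j$ be the total mass of the heavy parts at this level. Let $Z_j$ be the cost of the sets that come within distance $\delta_b/4$ of these parts.

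Choose one point from each part of $\mathcal P_b$ inside a heavy part. A heavy part contains more than $s$ parts of $\mathcal P_b$, so its diameter exceeds $\delta_b$. The drawing is connected, and so it leaves the ball of radius $\delta_b/4$ around each chosen point. The sets meeting such a ball therefore have cost at least $\delta_b/4$. One set meets at most $s$ of these balls, since their centers are then pairwise within distance $\delta_b$. Thus $Z_j\ge M_j/(4s)$.

Replace all these sets by the $\delta_b$-neighborhoods of the heavy parts. Each neighborhood has diameter at most $2\beta\delta_j\le\delta_{j+1}/2$, as required for the next reset level. By heaviness, the neighborhoods cost at most $M_j/(8s)$ in total. So the cost of the cover falls by at least $M_j/(8s)$. Since the cost stays nonnegative, the lemma follows. ∎

**Lemma 5.6.** *Summing $\delta_j$ over all triggers, where $j$ is the level of the trigger, gives at most $16000\,\|E_{\rm light}\|$.*

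*Proof.* For each trigger $x,y$ at level $j$, fix a shortest $x$–$y$ path $P$ in $E_{\rm light}$. Its length is at most $202\omega_j$, and all its subpaths have stretch at most $1+\epsilon$.

The paths of distinct triggers at level $j$ are disjoint. Otherwise, the canonical path of the later trigger lies within $606\omega_j$ of the point $x$ of the earlier one. Lemma 5.2(b) then shows that the later pair is not a trigger.

Say that the trigger *shields at level $j$* each edge of $P$ of length at most $\omega_j$. Let $F$ be the set of edges of $P$ that were shielded at lower levels. We claim that $\|F\|<\|P\|/2$.

Suppose not. For $f\in F$, put $\omega(f)=\omega_i$, where $i<j$ is a level at which $f$ was shielded, say by the trigger $x',y'$. The endpoints of a window starting with $f$ form an $i$-pair. Its canonical path lies within $404\omega_i$ of $x'$, so it meets only active parts of $\mathcal P_i$. By Lemma 5.2(b), we may apply Lemma 5.3 with $\rho=100\lambda$. This gives $\mathsf{sur}(x,y)\ge22\lambda\|xy\|$ just before the pair is processed, contradicting the definition of a trigger.

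Charge the trigger to the edges of $P\setminus F$, which total at least $\omega_j/4=\delta_j/8000$. An edge is charged at most once per level. If it is charged at level $j$ and has length at most $\omega_j$, then it is shielded and is never charged again. Otherwise its length lies in $(\omega_j,202\omega_j]$, which happens for at most one $j$. So each edge is charged at most twice. ∎

**Putting it all together.** Each trigger activates at most $s$ light parts. By (1) and Lemmas 5.5 and 5.6, the edges added to $R$ have weight at most
$$\zeta\big(8s\cdot\mathsf{mst}(X)+16s^2\beta\cdot16000\,\|E_{\rm light}\|\big)\le\eta\|E_{\rm light}\|$$
when $K_0$ is large enough. Together with Lemma 4.2 and Sections 5.2 and 5.3, this proves Theorem 5.1. ∎

## 6 A Matching Lower Bound

A *Label Cover* instance is a bipartite graph with sides $A,B$, an alphabet $\Sigma$, and a map $\pi_{uv}:\Sigma\to\Sigma$ for every edge $uv$, where $u\in A$ and $v\in B$. A labeling $a$ satisfies $uv$ if $\pi_{uv}(a(u))=a(v)$. The *value* is the largest fraction of edges that a labeling satisfies.

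We use the standard consequence of the PCP and parallel repetition theorems [ALM+98, Raz98, Fei98]. There is a constant $c_0>0$ such that, for every $R$, a 3SAT formula of size $n_0$ can be reduced in time $n_0^{O(R)}$ to a biregular instance with $|\Sigma|=2^{O(R)}$. The value is $1$ if the formula is satisfiable, and at most $2^{-c_0R}$ otherwise.

### 6.1 The Construction

Given a large integer $M$, put
$$\mu=\frac1{100M},\qquad\xi=\mu^2,\qquad t=\frac1\xi,\qquad m=\lceil\xi^{-2}\ln(|\Sigma|+1)\rceil,\qquad r=tm.$$
Let $Z$ be a power of two in $[10^4M^3,\,2\cdot10^4M^3]$, and put $\ell=Z/\xi^2$. Since $r=O(M^6R)$, we can choose $R=O(\log M)$ so that
$$r^2\ell^2\,2^{-c_0R}\le\xi.\tag{3}$$

Let $\mathcal F$ be a uniform, pairwise independent family of maps $\Sigma\to\mathbb F_Z$. Affine maps give such a family with $|\mathcal F|\le Z^2|\Sigma|$. Put $J_0=(|A||\Sigma|rZ)^{C}$ for a large integer constant $C$, and let $J=|\mathcal F|J_0$ and $K=|A|J$. A *digit* is an element of $A\times\mathcal F\times\mathbb Z_{J_0}$, which we also identify with a number in $\{0,\dots,K-1\}$. Finally, put
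$$p=(r+1)r^M(3K)^{2M},\qquad W=p^2K^M.$$

**Wires.** Take a complete ordered $r$-ary tree of height $M$. Each node has a *wire* $(q,y)$ for every $q\in\mathbb Z_p^2$ and every string of digits $y=(y_1,\dots,y_M)$. At the leaves we keep only the wires with $y_1=0$. A wire is an edge with its own two endpoints, its *entry* and its *exit*. An internal node thus has $W$ wires, and a leaf has $W/K$. The height of a wire is the height of its node.

Define
$$z_h(y)=\sum_{i\le h}y_i(3K)^{M-i},\qquad\mathbf v_h(y)=\big(z_h(y),\,z_h(y)^2\big),$$
$$\Delta_0(y)=0,\qquad\Delta_h(y)=(r+1)\mathbf v_h(y)+r\Delta_{h-1}(y).$$
These quantities depend only on $y_1,\dots,y_h$. The entry of a wire $e=(q,y)$ of height $h$ has *position* $q$, and its exit has position $q+\Delta_h(y)$.

For $h\ge1$, the *$i$-th cell* of $e$ is the set of wires at the $i$-th child that have entry position $q+i\mathbf v_h(y)+(i-1)\Delta_{h-1}(y)$ and whose strings agree with $y$ outside digit $h$. Each cell is the $i$-th cell of exactly $K$ wires, one for each value of $y_h$.

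**Options.** An *option* for $e$ is a sequence $e_1,\dots,e_r$, with $e_i$ in the $i$-th cell, of the following form. A wire of height $1$ has cells of size one, and hence a single option.

For each wire $e$ of height $h\ge2$, make the following independent random choices. Split $\{1,\dots,r\}$ into $t$ consecutive blocks of size $m$, and view labels as integers in $[0,|\Sigma|)$.

1. Choose $v\in B$ uniformly, and independent uniform neighbors $u_1,\dots,u_t$ of $v$.
2. For each index $i$, say in block $j$, choose $o_i\in\mathbb Z_{J_0}$ uniformly. For each label $a$, choose $\varphi\in\mathcal F$ uniformly subject to $\varphi(a)=0$. Let $e[i,a]$ be the wire of the $i$-th cell whose digit $h$ is $(u_j,\varphi,o_i+a)$.

Every sequence of labels $a_1,\dots,a_t$ with $\pi_{u_1v}(a_1)=\dots=\pi_{u_tv}(a_t)$ defines an option, in which $e_i=e[i,a_j]$ for $i$ in block $j$.

For each option, add *connectors owned by $e$*. They join the entry of $e$ to the entry of $e_1$, the exit of each $e_i$ to the entry of $e_{i+1}$, and the exit of $e_r$ to the exit of $e$. Each of them changes the position by $\mathbf v_h(y)$. For fixed $i$, the wires $e[i,a]$ are distinct. Therefore, any sequence of child wires joined by connectors owned by $e$ is an option.

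**Lengths.** Let $N\le4r^MW$ be the number of vertices, and put
$$\tau=N^{-3},\qquad\epsilon=\frac{\tau^2}{10Mr^M}.$$
Assign the interval $[0,r^M]$ to the root, and divide the interval of each node equally among its children. Give entries and exits the left and right endpoint of their node's interval as a nominal coordinate. Sort the vertices by nominal coordinate. Among ties, put exits first, by increasing height, and then entries, by decreasing height. Add $\tau$ times its rank to the coordinate of each vertex. All wires and connectors now run from left to right.

The *span* of an edge is the difference between the coordinates of its endpoints. We assign lengths as follows.

- A connector has length equal to its span.
- A wire of height $h$ has length equal to its span minus $\epsilon hr^h/2$. This lies in $[r^h/2,\,2r^h]$.
- Consecutive vertices are also joined by a *spine* edge, whose length is $1+\tau$ times its span.

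Call this graph $G$. Every length is between $1-\epsilon M/2$ and $1+\tau$ times the span. Because of the spine, the metric of $G$ embeds in the line with distortion $1+o(1)$. Moreover,
$$\log N=O(M\log(rK))=O(M\log M\log n_0),\qquad\log(1/\epsilon)=\Theta(\log N).\tag{4}$$

### 6.2 Completeness

Put $T=3MWr^M/Z$.

**Lemma 6.1.** *If the formula is satisfiable, then $G$ has a $(1+\epsilon)$-spanner of weight at most $T$.*

*Proof.* Fix a labeling $a$ that satisfies all edges. Take all connectors and spine edges, which weigh at most $5r^M$ in total, and all wires of height $0$. For $1\le h<M$, take the wires of height $h$ whose digit $y_{h+1}=(u,\varphi,o)$ satisfies $\varphi(a(u))=0$. Each node contributes at most $W/Z$ wires, so the total weight is at most $T$.

Every wire $e$ of height $h\ge1$ has an option consisting of chosen wires. For $h\ge2$, it is given by the labels $a(u_1),\dots,a(u_t)$. The path through this option is longer than $e$ by exactly $\epsilon r^h/2\le\epsilon\|e\|$. So every edge of $G$ is spanned with stretch at most $1+\epsilon$. ∎

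### 6.3 Soundness

A *route* for a wire is either the wire itself, or the path through one of its options with each child wire replaced by a route. A path is *forward* if it runs from left to right and uses no spine edge.

**Lemma 6.2.** *Every forward path between the endpoints of a root wire $e=(q,y)$ is a route for $e$.*

*Proof.* A forward path that enters a node either uses a wire of that node, or visits its $r$ children in order using $r+1$ connectors. Repeatedly replace the wires of positive height on the path by arbitrary options. The expanded path contains all the original connectors and has exactly $r+1$ connectors for each internal node. Expand the single wire $e$ in the same way, to get a reference path. On the reference path, each connector owned at height $h$ has displacement $\mathbf v_h(y)$.

The displacements $(z,z^2)$ of the connectors have equal sums modulo $p$ on the two paths. By the choice of $p$, the sums are equal over the integers. Hence $\sum(z-z_M(y))^2$ is the same on both paths.

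At height $h$, every possible value of $z$ is a multiple of $(3K)^{M-h}$, and
$$0\le z_M(y)-z_h(y)<\tfrac13(3K)^{M-h}.$$
So $z_h(y)$ uniquely minimizes each term at that height. It follows that the owner of every connector at height $h$ on our path has first $h$ digits $y_1,\dots,y_h$.

We now show by induction on $h$ that if the path reaches the entry of a wire $f$ of height $h$, then it continues with a route for $f$. This is clear if it uses $f$. Otherwise, its next connector is owned by $f$ and leads to a wire $f_1$ in the first cell of $f$. By induction, the path reaches the exit of $f_1$. The owner of the next connector has the same first cell as $f$ and the same digit $h$, so it is $f$. Repeating this argument through the $r$ children proves the claim. ∎

From now on, assume that the formula is unsatisfiable. Consider a node of height $h\ge2$. For an index $i$ in block $j$, a cell $C$ at the $i$-th child, and $u\in A$, the *class* $(i,C,u)$ consists of the node's wires whose $i$-th cell is $C$ and for which $u_j=u$. The node has $rW/J$ classes, each of expected size $J$.

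A set of wires at this node is *spread* if it contains at most $\mu_hJ$ wires from each class, where $\mu_h=\mu+(M-h)\xi\le2\mu$. At height $1$, every set is spread.

**Lemma 6.3 (Almost disjoint options).** *With probability at least $2/3$, both of the following hold.*

- *(a) The root has a spread set of at least $\mu W/2$ wires.*
- *(b) Let $P$ be any spread set at a node of height at least $2$, and choose any option $e_1,\dots,e_r$ for each $e\in P$. Then there are spread sets $P_i\subseteq\{e_i:e\in P\}$ with*
$$\frac1r\sum_{i=1}^r\big(|P|-|P_i|\big)\le8\xi W.$$

*Proof.* We expose the two steps of the random construction in turn. Note that $\xi^2J\gg\log N$ by the choice of $J_0$.

*Step 1.* By the Chernoff bound, with high probability every class has size at most $(1+\xi)J$. Given this event, sample each root wire with probability $3\mu/4$. A second application of the Chernoff bound proves (a).

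Fix a node and assign a list of at most $\ell$ labels to each triple $(i,C,u)$. A wire lies in one class for each $i$, so it has $r$ lists. Call the wire *lucky* if two of its lists, from different blocks $j\ne j'$, contain labels $a,a'$ with $\pi_{u_jv}(a)=\pi_{u_{j'}v}(a')$.

Fix the two indices and a place in each list. The labels $a$ and $a'$ are then functions of $u_j$ and $u_{j'}$, respectively. They agree in this sense with probability at most $2^{-c_0R}$, since $v$ could be labeled $\pi_{u_{j'}v}(a')$ for a random neighbor $u_{j'}$. By (3), a wire is lucky with probability at most $\xi$.

Wires are independent, so by Hoeffding's inequality more than $2\xi W$ of them are lucky with probability at most $e^{-2\xi^2W}$. There are at most $2^{|\Sigma|rW/J}\le e^{\xi^2W}$ assignments of lists. Hence, with high probability, *every* assignment at every node has at most $2\xi W$ lucky wires. Fix an outcome of step 1 with all these properties.

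*Step 2.* Fix a node of height $h\ge 2$, a spread set $P$, and the label sequence of an option for each $e\in P$. The wires $e_i$ are then independent random variables. Let $\mathsf{loss}_i$ be $|P|$ minus the largest size of a spread subset of $\{e_i:e\in P\}$. To bound the expectation of $\sum_i\mathsf{loss}_i$, we discard pairs $(e,i)$ in four stages.

**(i)** For a class $(i,C,u)$, let $n_a$ count its members in $P$ that use label $a$ at index $i$. Call $a$ *crowded* if $n_a>J/\ell$. A class has at most $\ell$ crowded labels, so these form an assignment of lists. A wire that is not lucky uses crowded labels in at most one block. Discard all pairs that use crowded labels. There are at most $2\xi Wr+Wm=3\xi rW$ of them.

**(ii)** Let $f\in C$ have digit $h$ equal to $(u,\varphi,o)$. The expected number of remaining pairs $(e,i)$ with $e_i=f$ is
$$\psi(f)=\frac ZJ\sum_{a\text{ not crowded}}n_a\,\mathbf 1[\varphi(a)=0].$$
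Over the $J$ choices of $(\varphi,o)$, this function has mean at most $\mu_h$. By pairwise independence, its variance is at most
$$\frac Z{J^2}\sum_{a\text{ not crowded}}n_a^2\le\frac Z\ell=\xi^2.$$
Thus $\sum_f\max\{0,\psi(f)-\mu_h\}\le\xi W$ at each child. Independently keep each pair that lands on $f$ with probability $\min\{1,\mu_h/\psi(f)\}$. This discards at most $\xi rW$ pairs in expectation.

**(iii)** The number of surviving pairs on a wire $f$ is a sum of independent indicators with mean at most $\mu_h$. Discard all but one of them. The expected number discarded is at most $\mu_h^2/2\le2\xi$ per wire, or $2\xi rW$ in total.

**(iv)** If $h>2$, consider a class at a child. The number of pairs that land in it and survive stage (ii) is a sum of independent indicators. Its mean is at most $\mu_h(1+\xi)J\le\mu_{h-1}J-1$, and its variance is at most $J$. Enforcing the bound $\mu_{h-1}J$ therefore costs at most $\sqrt J$ discards in expectation. Over all classes at all children, this is at most $r^2W/\sqrt J\le\xi rW$.

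Hence $\mathbb E\sum_i\mathsf{loss}_i\le7\xi rW$. Changing one variable $e_i$ changes the sum by at most $1$, and there are at most $rW$ variables. By the bounded differences inequality [McD89], the sum exceeds $8\xi rW$ with probability at most $e^{-2\xi^2rW}$. There are at most $(|\Sigma|+1)^{tW}\le e^{\xi^2rW}$ choices of $P$ and its label sequences. A union bound over these choices and over all nodes proves (b). ∎

**Lemma 6.4.** *When the conclusions of Lemma 6.3 hold, every subgraph $H$ of weight at most $MT$ has stretch greater than $1+M\epsilon/8$.*

*Proof.* Let $b_h$ be the fraction of the wires of height $h$ that belong to $H$. Since $\|H\|\ge\frac12Wr^M\sum_{h\ge1}b_h$, we have
$$\sum_{h\ge1}b_h\le\frac{6M^2}{Z}\le\frac\mu{10}.$$

Put $\mathsf{cov}(e)=0$ for wires of height $0$. For any other wire, put $\mathsf{cov}(e)=1$ if $e\in H$. Otherwise, let $\mathsf{cov}(e)$ be the maximum of $\frac1r\sum_i\mathsf{cov}(e_i)$ over its options.

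Let $P$ be a spread set at height at least $2$. Apply Lemma 6.3(b) to maximizing options. Since $\mathsf{cov}\le1$,
$$\sum_{e\in P}\mathsf{cov}(e)\le|P\cap H|+8\xi W+\frac1r\sum_{i=1}^r\sum_{f\in P_i}\mathsf{cov}(f).$$
At height $1$, the left side equals $|P\cap H|$. Start with the set $P$ from Lemma 6.3(a) and iterate down the tree. This gives
$$\sum_{e\in P}\mathsf{cov}(e)\le W\sum_{h\ge1}b_h+8M\xi W\le0.18\,\mu W<|P|/2.$$
So some root wire $e$ has $\mathsf{cov}(e)<1/2$. Let $S\le2r^M$ be its span, so that $\|e\|=S-\epsilon Mr^M/2$. Consider any path in $H$ between its endpoints.

If the path uses a spine edge or moves left, then its length is at least
$$(1-\epsilon M/2)S+\tau^2>(1+\epsilon M)\|e\|.$$

Otherwise it is a route, by Lemma 6.2. By induction on routes, the sum of $r^h$ over its wires of positive height $h$ is at most $\mathsf{cov}(e)\,r^M$. Its length is therefore greater than
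$$S-\epsilon Mr^M/4=\|e\|+\epsilon Mr^M/4\ge(1+M\epsilon/8)\|e\|.\qquad∎$$

**Proof of Theorem 1.1.** Suppose that an algorithm is $(c,c)$-instance optimal for weight on the metric of $G$, where $c\le M/8$. By Lemma 6.1, its output weighs at most $MT$ when the formula is satisfiable. By Lemma 6.4, its output weighs more than $MT$ with probability at least $2/3$ when the formula is unsatisfiable. The algorithm therefore decides 3SAT.

For constant $c$, take $M$ to be a constant. The reduction then runs in polynomial time. For $c=\log^{1-\gamma}(1/\epsilon)$, take $M=\lceil(\log n_0)^{2/\gamma}\rceil$. By (4), the reduction runs in quasi-polynomial time and $\log(1/\epsilon)=O(M^{1+\gamma/2}\log M)$. Hence $c\le M/8$ for all large $n_0$. ∎
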